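\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{Critical branching random walks in random environment:\\
survival exponents and stable limits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the critical branching random walk on $\Z^d$, $d\ge3$, whose offspring laws are uniformly bounded and are sampled independently at every site and in every generation. The decay of its survival probability turns out to be governed by the critical moment exponent $p$ of the associated directed polymer. Kolmogorov's rate $1/n$ holds only if $p>2$. If $1+2/d<p<2$, then the survival probability is asymptotic to a constant times $n^{-1/(p-1)}$, and the rescaled population converges to the superprocess with $p$-stable branching. Thus a bounded and uncorrelated environment produces branching of infinite variance, with an index that varies continuously with the strength of the noise. We also determine the Yaglom limit and the process conditioned to never go extinct.
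\end{abstract}

\section{Introduction and main results}

Branching processes in random environment go back to Smith and Wilkinson \cite{SW}. They are well understood as long as the whole population shares one environment; see \cite{KV}. The picture is most explicit for the diffusion approximation of Kurtz \cite{Kurtz}. For this diffusion, B\"oinghoff and Hutzenthaler \cite{BH} computed the exact decay of the survival probability in five regimes and identified the process conditioned to never go extinct. In the critical case a common environment slows the decay from Kolmogorov's $1/n$ to $1/\sqrt n$.

A population that is spread over space meets different conditions at different places. The basic model for this was proposed by Birkner, Geiger and Kersting \cite{BGK}. We answer three questions for its critical version in dimensions $d\ge3$. How fast does the survival probability decay? What replaces the diffusion approximation? What does the conditioned process look like? We shall see that local noise speeds up extinction and creates a continuum of new exponents.

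We begin with the model. Fix integers $d\ge3$ and $K\ge2$. The environment $\Pi=(Q_{t,x})_{t\in\Z,\,x\in\Z^d}$ consists of independent and identically distributed random probability measures on $\{0,\dots,K\}$. Let $m_{t,x}$ be the mean of $Q_{t,x}$, and let $m$ be a generic copy. Throughout we assume that
\begin{equation}\label{eq:ass}
 \E[m]=1,\qquad \Var(m)>0,\qquad m\ge 1/K .
\end{equation}
To obtain generation $t$, each individual of generation $t-1$ takes one step of a simple random walk. On arriving at $x$ it is replaced by a number of children with law $Q_{t,x}$. Given $\Pi$, all these choices are independent. We write $Z_t(x)$ for the number of individuals at $x$ in generation $t$ and $|Z_t|$ for their total number. Unless stated otherwise there is a single ancestor, at the origin. The measure $\P$ includes the average over $\Pi$, and $\sigma^2>0$ denotes the variance of the averaged offspring law $\E[Q_{t,x}]$.

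The role of the associated random walk is played by
\[
 W_n(x):=\E[Z_n(x)\mid\Pi],\qquad W_n:=\sum_xW_n(x).
\]
These are the normalized partition functions of the directed polymer with weights $m_{t,x}$. The martingale $(W_n)$ has a limit $W_\infty$. We set
\[
 p:=\sup\Bigl\{q\ge1\colon \sup_n\E[W_n^q]<\infty\Bigr\}<\infty .
\]
Junk \cite{J1} showed that $W_\infty>0$ almost surely (weak disorder) if and only if $p>1$. Our proofs use the following results on polymers.

\begin{proposition}[Junk \cite{J1,J2}; Junk and Lacoin \cite{JL1,JL2}]\label{p:input}
If $p=1$, then $\lim_nn^{-1}\E[\log W_n]<0$. If $p>1$, then $p\ge1+2/d$, and there is a constant $C$ such that each of the variables $Y=W_\infty$, $Y=\sup_nW_n$ and $Y=\sup_{n,x}W_n(x)$ satisfies
\begin{equation}\label{eq:tail}
 C^{-1}t^{-p}\le\P(Y>t)\le Ct^{-p},\qquad t\ge1 .
\end{equation}
\end{proposition}

All values $p\ge1+2/d$ that matter below do occur. Take for example $m=e^{\beta U}/\E[e^{\beta U}]$ with $U$ uniform on $[0,1]$. There are thresholds $0<\beta_2<\beta_c<\infty$ such that $p>2$ for $\beta<\beta_2$ and $p=1$ for $\beta>\beta_c$. In between, $p$ decreases continuously from $2$ to $1+2/d$; see \cite{J3,JL1,JL2}.

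Our first theorem gives the survival probability for every environment satisfying \eqref{eq:ass}. Put $\ell(t):=\E[\min(W_\infty,t)^2]$.

\begin{theorem}\label{t:survival}
As $n\to\infty$, we have
\begin{alignat}{2}
 \P(|Z_n|>0)&\sim\frac{2}{\sigma^2\,\E[W_\infty^2]\,n}&\qquad&\text{if }p>2,\label{eq:s1}\\
 \P(|Z_n|>0)&\sim\frac{2}{\sigma^2\,n\,\ell(n)}\asymp\frac1{n\log n}&&\text{if }p=2,\label{eq:s2}\\
 \P(|Z_n|>0)&\sim\bigl(\kappa(p-1)n\bigr)^{-1/(p-1)}&&\text{if }1+2/d<p<2,\label{eq:s3}\\
 \P(|Z_n|>0)&=n^{-d/2+o(1)}&&\text{if }p=1+2/d,\label{eq:s4}\\
 \P(|Z_n|>0)&\le Ce^{-cn}&&\text{if }p=1,\label{eq:s5}
\end{alignat}
where $\kappa,c,C\in(0,\infty)$ depend only on $d$ and on the law of the environment.
\end{theorem}

\noindent Section~\ref{sec:survival} contains the proof. In the example above, the decay exponent equals $1$ up to $\beta_2$, then increases continuously to $d/2$, and is infinite beyond $\beta_c$. No non-lattice condition is needed in \eqref{eq:s3}. The constant in \eqref{eq:s1} is explicit: $\E[W_\infty^2]=(1-r_d)/(1-r_d\E[m^2])$, where $r_d$ is the return probability of the simple random walk.

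The following heuristic explains \eqref{eq:s3}. If the survival probability has a small value $v$, then its conditional version given $\Pi$ should be distributed roughly like $\min(1,vW_\infty)$. One more generation decreases $v$ by a multiple of the second moment of this variable. By \eqref{eq:tail}, that moment has order $v^p$ when $p<2$. This suggests the equation $v'=-\kappa v^p$ of stable branching. In terms of the population, an individual now and then meets a short run of exceptionally good conditions and founds a family of macroscopic size.

The next theorem confirms this at the level of the whole process. For $p>1+2/d$ define
\[
 \alpha:=\min(p,2)-1,\qquad
 \eps_n:=\begin{cases}n^{-1/\alpha}&\text{if }p<2,\\ 1/(n\ell(n))&\text{if }p\ge2,\end{cases}
 \qquad
 X^n_t:=\eps_n\sum_xZ_{\lfloor nt\rfloor}(x)\,\delta_{x/\sqrt n}.
\]
The sequence $(\eps_n)$ is regularly varying with index $-1/\alpha$. Let $\kappa$ be the constant in \eqref{eq:s3} if $p<2$, and put $\kappa:=\sigma^2/2$ if $p\ge2$. Let $(T_s)$ be the semigroup on $\R^d$ generated by $\frac1{2d}\Delta$. Given times $0<t_1<\dots<t_k$ and bounded, uniformly continuous functions $\varphi_1,\dots,\varphi_k\ge0$, let $V$ be the unique bounded nonnegative solution of
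\begin{equation}\label{eq:V}
 V_s=\sum_{i\colon t_i\ge s}T_{t_i-s}\varphi_i-\kappa\int_s^{t_k}T_{r-s}\bigl(V_r^{1+\alpha}\bigr)\,dr,\qquad 0\le s\le t_k .
\end{equation}
The superprocess $X$ with this motion and branching mechanism $\kappa v^{1+\alpha}$, started from a finite measure $\mu$, is characterized by $\E[\exp(-\sum_i\ip{X_{t_i}}{\varphi_i})]=\exp(-\ip{\mu}{V_0})$; see \cite{Dawson}.

\begin{theorem}\label{t:super}
Assume $p>1+2/d$. Starting from one ancestor, we have
\begin{equation}\label{eq:canonical}
 \lim_{n\to\infty}\frac1{\eps_n}\E\Bigl[1-\exp\Bigl(-\sum_{i=1}^k\ip{X^n_{t_i}}{\varphi_i}\Bigr)\Bigr]=V_0(0).
\end{equation}
Starting from $\lfloor z/\eps_n\rfloor$ ancestors at the origin, where $z>0$, the finite-dimensional distributions of $(X^n_t)_{t>0}$ converge to those of $X$ started from the random measure $zW_\infty\delta_0$.
\end{theorem}

\noindent Section~\ref{sec:super} contains the proof. The limit is super-Brownian motion for $p\ge2$. For $p<2$ it is a process with jumps and infinite variance, although no individual ever has more than $K$ children. The environment enters the limit only through $\alpha$, $\kappa$ and the initial mass.

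Finally we condition on survival.

\begin{corollary}\label{c:cond}
Assume $p>1+2/d$ and put $\pi_n:=\P(|Z_n|>0)$. For every $\lambda>0$,
\begin{equation}\label{eq:yaglom}
 \lim_{n\to\infty}\E\bigl[e^{-\lambda\pi_n|Z_n|}\bigm||Z_n|>0\bigr]=1-(1+\lambda^{-\alpha})^{-1/\alpha}.
\end{equation}
For every $t$ and every event $E$ determined by $Z_0,\dots,Z_t$,
\begin{equation}\label{eq:Q}
 \lim_{n\to\infty}\P\bigl(E\bigm||Z_n|>0\bigr)=\E\bigl[|Z_t|;E\bigr].
\end{equation}
\end{corollary}

\noindent Section~\ref{sec:cond} contains the proof. For $p<2$ the law in \eqref{eq:yaglom} is the one found by Zolotarev and Slack \cite{Slack} for offspring laws of infinite variance. The size-biased law in \eqref{eq:Q} has the usual backbone description \cite{LPP}. An immortal individual performs a simple random walk, the environment along its path is reweighted by $m$, and its offspring numbers are size-biased.

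We now discuss earlier work. For this model, Yoshida \cite{Yoshida} proved a central limit theorem in the supercritical case. Comets and Yoshida \cite{CY} and Garet and Marchand \cite{GM} settled when survival is possible. Scaling limits in which the environment becomes weak, and persists in the limit, are due to Mytnik \cite{Mytnik} and Nakashima \cite{Nakashima}; here the environment is not rescaled. For superprocesses in random environment started from Lebesgue measure, Hong, Xiong and Xu \cite{HXX} recently found the transition between persistence and local extinction. That $p$ governs the fluctuations of spatial averages of polymer partition functions was discovered by Junk \cite{J2}. We are not aware of an earlier extinction rate for the critical process in weak disorder, nor of a stable superprocess limit arising from bounded offspring in this way. The bound \eqref{eq:s5} is an immediate consequence of \cite{JL1} and is included for completeness.

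The proof has two main steps. Section~\ref{sec:rv} upgrades the bounds \eqref{eq:tail} to exact asymptotics for Laplace transforms. It uses a maximum principle of Choquet--Deny type, as in Kesten's renewal theory \cite{Kesten}. It also uses the idea of Junk and Lacoin \cite{JL1,JL2} that the polymer is localized when its mass first exceeds a high level, and a concentration-compactness argument like that of \cite{BC}. Section~\ref{sec:local} shows that the nonlinear recursion for the Laplace transform is locally a function of the linear polymer, accurately enough to capture the rare events that cause extinction.

Our results have three limitations. At $p=1+2/d$ we find only the exponent. We do not prove tightness in path space in Theorem~\ref{t:super}. For $p<2$ we have no closed formula for $\kappa$.

\section{The Laplace transform and moment estimates}\label{sec:prelim}

From now on $C$ and $c\le1$ denote positive constants that may change from line to line. They depend only on $d$, on the law of the environment and on parameters fixed in advance. Further dependence is shown by subscripts. Let $P$ be the transition matrix of the simple random walk, and let $\F$ be the set of nonnegative, finitely supported functions on $\Z^d$. Matrices act on elements of $\F$ from the right and on all other functions from the left. We write $\ip gv=\sum_xg(x)v(x)$.

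\subsection{The backward recursion}

Put $F_{t,x}(v):=1-\sum_kQ_{t,x}(k)(1-v)^k$ for $v\in[0,1]$. This function is increasing and concave, with $F_{t,x}'\le m_{t,x}$ and $0\le m_{t,x}v-F_{t,x}(v)\le K^2v^2$. The polynomial $\Lambda(v):=v-\E[F_{t,x}(v)]$ satisfies
\begin{equation}\label{eq:Lambda}
 \Lambda(v)=\tfrac12\sigma^2v^2+O(v^3),\qquad cv^2\le\Lambda(v)\le Cv^2 .
\end{equation}
For $v\colon\Z^d\to[0,1]$ define $\Psi_tv:=P(F_t(v))$ and $A_tv:=P(m_tv)$, where $F_t$ and $m_t$ act site by site. Then $|\Psi_tv-\Psi_tv'|\le A_t|v-v'|$. By the branching property, for one ancestor at $x$,
\[
 1-\E\Bigl[\prod_y(1-v(y))^{Z_n(y)}\Bigm|\Pi\Bigr]=\Psi_1\cdots\Psi_nv(x).
\]
The maps $\Psi_t$ are independent and identically distributed, so we may reverse their order. We therefore study, for deterministic $u_0$, the recursion
\begin{equation}\label{eq:rec}
 u_j=\Psi_ju_{j-1}=Pu_{j-1}+P\bigl((m_j-1)u_{j-1}\bigr)-PR_j,
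\end{equation}
where $R_j:=m_ju_{j-1}-F_j(u_{j-1})\in[0,K^2u_{j-1}^2]$. Taking expectations gives
\begin{equation}\label{eq:mean}
 \E[u_j]=P\,\E[u_{j-1}]-P\,\E[\Lambda(u_{j-1})].
\end{equation}
To treat several times at once we allow \emph{inputs}. An input $\chi\ge0$ at time $j$ is a deterministic function, and it replaces $u_j$ by $1-(1-u_j)e^{-\chi}$. This operation is increasing and $1$-Lipschitz in $u_j$.

Let $G_n(v):=\E[1-(1-v)^{|Z_n|}]$ for $v\in[0,1]$. This is $\E[u_n(0)]$ for $u_0\equiv v$ and no inputs, and $G_n(1)=\pi_n$. Compositions of the $\Psi_t$ are increasing and concave. Hence Jensen's inequality yields
\begin{equation}\label{eq:jensen}
 G_{n+n'}(v)\le G_{n'}(G_n(v)).
\end{equation}

For $p>1$ we also need the stationary solution $w_j:=\lim_{l\to\infty}A_jA_{j-1}\cdots A_{j-l}\mathbf 1$ of the linear recursion $w_j=A_jw_{j-1}$. It depends only on the environment up to time $j$, and each $w_j(x)$ has the law of $W_\infty$.

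\subsection{Moment estimates}

For $0\ne g\in\F$ and $r>1$ put
\[
 \omega(g):=\frac{\|g\|_\infty}{\|g\|_1},\qquad N_r(g):=\sum_{l\ge0}\|gP^l\|_r^r,\qquad a_r:=\frac{d(r-1)}2 .
\]
We have $\|gP^l\|_r^r\le\|g\|_1^r\min(\omega(g)^{r-1},C(1+l)^{-a_r})$. If $r>1+2/d$, then $a_r>1$ and therefore
\begin{equation}\label{eq:N}
 N_r(g)\le C\|g\|_1^r\,\omega(g)^c,\qquad N_r(gP^l)\le C\|g\|_1^r(1+l)^{1-a_r}.
\end{equation}

\begin{lemma}\label{l:deloc}
Let $1\le q<p$. Then $\max_xW_k(x)\to0$ almost surely. For each $c\in(0,1]$,
\[
 \theta_k:=\E\bigl[W_k^q\,\omega(W_k(\cdot))^c\bigr]\to0\qquad\text{as }k\to\infty .
\]
\end{lemma}

\begin{proof}
Since $W_{k+1}\le KW_k$, the martingale $W$ is bounded when stopped on exceeding a given level. Its conditional variances $\Var(m)\|W_k(\cdot)P\|_2^2$ are therefore almost surely summable. This gives the first claim. The second follows by dominated convergence, because $\E[\sup_kW_k^q]<\infty$.
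\end{proof}

We shall use the inequality of von Bahr and Esseen \cite{vBE}: martingale differences satisfy $\E|\sum\Delta_i|^r\le2\sum\E|\Delta_i|^r$ for $r\in[1,2]$. All our martingales reveal the environment site by site, in increasing order of time. In particular, if each $Y_i$ depends only on the environment up to time $i$, then
\begin{equation}\label{eq:mart}
 \E\Bigl|\sum_{l=l_1}^{l_2}\ip{gP^l}{(m_{j-l+1}-1)Y_{j-l}}\Bigr|^r\le C\,N_r(gP^{l_1})\sup\E|Y_{j-l}(y)|^r .
\end{equation}
The supremum runs over $l_1\le l\le l_2$ and $y$ in the support of $gP^l$.

\begin{lemma}\label{l:conc}
Let $r\in(1,2]$ and $g\in\F$. Every solution of \eqref{eq:rec}, with or without inputs, satisfies
\[
 \E\bigl|\ip g{u_j-\E[u_j]}\bigr|^r\le C\,N_r(g)\sup_{i,y}\E[u_i(y)^r].
\]
If $r<p$, then also $\E|\ip g{w_j-1}|^r\le CN_r(g)$.
\end{lemma}

\begin{proof}
Changing $Q_{i,y}$ changes $F_{i,y}(u_{i-1}(y))$ by at most $Ku_{i-1}(y)$. It therefore changes $\ip g{u_j}$ by at most $Ku_{i-1}(y)\,(gA_j\cdots A_{i+1}P)(y)$. Averaging over the later generations, the martingale difference at $(i,y)$ is at most $Ku_{i-1}(y)\,(gP^{j-i+1})(y)$ in absolute value. This proves the first bound. For the second, iterate $w_j=Pw_{j-1}+P((m_j-1)w_{j-1})$ to obtain
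\begin{equation}\label{eq:wexp}
 \ip g{w_j}=\|g\|_1+\sum_{l\ge1}\ip{gP^l}{(m_{j-l+1}-1)w_{j-l}},
\end{equation}
and use \eqref{eq:mart}. The remainder $\ip{gP^l}{w_{j-l}}$ tends to $\|g\|_1$ by reverse martingale convergence and the zero--one law.
\end{proof}

\section{Regular variation of the conditional mean}\label{sec:rv}

In this section $1+2/d<p<2$. Let $\phi(t):=e^{-t}-1+t$, which is comparable to $\min(t,t^2)$ for $t\ge0$. For $f\in\F$ and $s\in(0,1]$ define
\[
 h_s(f):=s^{-p}\,\E\bigl[\phi(s\ip f{w_0})\bigr].
\]

\begin{proposition}\label{p:rv}
For every $f\in\F$, the limit $h(f)=\lim_{s\to0}h_s(f)$ exists and is finite.
\end{proposition}

Write $f_k:=fA_0A_{-1}\cdots A_{1-k}$. This is a Markov chain on $\F$. We have $\ip f{w_0}=\ip{f_k}{w_{-k}}$ with $f_k$ independent of $w_{-k}$. The mass $\|f_k\|_1$ is a martingale with limit $\ip f{w_0}$, and $\|f_k\|_\infty\to0$ almost surely by Lemma~\ref{l:deloc}. We call a function $h$ on $\F$ \emph{harmonic} if $h(f)=\E[h(f_1)]$ for all $f$. Put $\tau_t:=\inf\{k\colon\|f_k\|_1>t\}$. By \eqref{eq:tail},
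\begin{equation}\label{eq:tau}
 c_ft^{-p}\le\P(\tau_t<\infty)\le C_ft^{-p},\qquad t\ge\|f\|_1>0 .
\end{equation}

\subsection{General estimates}

\begin{lemma}\label{l:hs}
The functions $h_s$ are harmonic, increasing and translation invariant, and $\sqrt{h_s}$ is subadditive. Moreover,
\begin{gather}
 h_s(f)\le C\|f\|_1^p,\qquad h_s(f)\le Cs^{2-p}\|f\|_1^2+C\|f\|_1^p\,\omega(f)^c,\label{eq:hup}\\
 h_s(f)\ge c\|f\|_\infty^p\quad\text{if }s\|f\|_\infty\le1,\label{eq:hlow}\\
 0\le h_s(f+f')-h_s(f)-h_s(f')\le s^{2-p}\|f\|_1\|f'\|_1+C\sum_{l,y}\bigl((fP^l)(y)\,(f'P^l)(y)\bigr)^{p/2}.\label{eq:add}
\end{gather}
\end{lemma}

\begin{proof}
The first three properties are clear. Since $\phi(t)/t^2$ decreases, $\sqrt\phi$ is subadditive, and Minkowski's inequality transfers this to $\sqrt{h_s}$. By \eqref{eq:tail}, both $\E[\phi(tW_\infty)]$ and $\E[\min(1,tW_\infty)^2]$ are at most $Ct^p$ for all $t>0$. Jensen's inequality now gives the first bound in \eqref{eq:hup}. Monotonicity and the lower bound in \eqref{eq:tail} give \eqref{eq:hlow}.

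The function $\Phi(t)=\phi(|t|)$ has a bounded Lipschitz derivative. Hence $\Phi(a+b)\le\Phi(a)+\Phi'(a)b+C\Phi(b)$, and so $\E[\Phi(a+\sum\Delta_i)]\le\Phi(a)+C\sum\E[\Phi(\Delta_i)]$ for martingale differences. Applied to \eqref{eq:wexp}, this yields $h_s(f)\le s^{2-p}\|f\|_1^2+CN_p(f)$. The second bound in \eqref{eq:hup} follows from \eqref{eq:N}.

For \eqref{eq:add} use $\phi(a+b)-\phi(a)-\phi(b)=(1-e^{-a})(1-e^{-b})$ with $a=s\ip f{w_0}$ and $b=s\ip{f'}{w_0}$. The product of the expectations of the two factors is at most $s^2\|f\|_1\|f'\|_1$. As in Lemma~\ref{l:conc}, the martingale difference of $e^{-a}$ at the site $(1-l,y)$ is bounded by $\min(1,Ks\,w_{-l}(y)(fP^l)(y))$, and similarly for $e^{-b}$. Write the covariance as a sum over sites and apply the Cauchy--Schwarz inequality to each term.
\end{proof}

Subadditivity and \eqref{eq:hup} give
\begin{equation}\label{eq:cont}
 \bigl|\sqrt{h_s(f)}-\sqrt{h_s(f')}\bigr|\le\sqrt{h_s(|f-f'|)}\le C\|f-f'\|_1^{p/2}.
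\end{equation}
We may thus fix a sequence $s_k\to0$ along which $h_{s_k}$ converges pointwise on $\F$ to some $h$. This function is harmonic, increasing and translation invariant, $\sqrt h$ is subadditive, and
\begin{equation}\label{eq:h}
 c\|f\|_\infty^p\le h(f)\le C\|f\|_1^p\,\omega(f)^c .
\end{equation}
The upper bound shows that $h(f_k)\to0$ on $\{\tau_t=\infty\}$. So optional stopping gives
\begin{equation}\label{eq:stop}
 h(f)=\E\bigl[h(f_{\tau_t});\tau_t<\infty\bigr],\qquad t\ge\|f\|_1 .
\end{equation}

\begin{lemma}\label{l:loc}
There are $\eta,c>0$ such that for every $0\ne f\in\F$ there is $t\ge\|f\|_1$ with
\[
 \E\bigl[h(f_{\tau_t});\ \tau_t<\infty,\ \omega(f_{\tau_t})\ge\eta\bigr]\ge c\,h(f).
\]
\end{lemma}

\begin{proof}
Let $H(t):=\P(\tau_t<\infty)$. By the lower bound in \eqref{eq:tau}, there is $t\ge\|f\|_1$ with $H(2Kt)\ge(2K)^{-p-1}H(t)$. Let $E:=\{\tau_t<\infty,\ \omega(f_{\tau_t})\ge\eta\}$, and note that $t<\|f_{\tau_t}\|_1\le Kt$ if $\tau_t<\infty$. Fix $q\in(1+2/d,p)$. Start the chain from $g$ with $\|g\|_1\le Kt$ and $\omega(g)<\eta$. By Doob's inequality, Lemma~\ref{l:conc} and \eqref{eq:N}, its mass exceeds $2Kt$ with probability at most $C(Kt)^{-q}N_q(g)\le C\eta^c$. Hence
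\[
 (2K)^{-p-1}H(t)\le\P(E)+C\eta^cH(t).
\]
For small $\eta$, chosen independently of $f$, we get $\P(E)\ge cH(t)$. By \eqref{eq:h} and \eqref{eq:stop}, $\E[h(f_{\tau_t});E]\ge c(\eta t)^pH(t)$ and $h(f)\le C(Kt)^pH(t)$.
\end{proof}

\subsection{Homogeneity of the limit}

\begin{lemma}\label{l:hom}
We have $h(\lambda f)=\lambda^ph(f)$ for all $\lambda>0$ and $f\in\F$.
\end{lemma}

\begin{proof}
Choose $\mu_-<1<\mu_+$ in the support of the law of $m$. For an integer $b\ge2$ put $\lambda_b:=1+(\mu_+-\mu_-)/(b\mu_-)$. These numbers generate a dense subgroup of $(0,\infty)$, and $h$ is continuous. So it suffices to fix $b$ and $\lambda\in\{\lambda_b,1/\lambda_b\}$ and to prove that
\[
 \bar r:=\sup_{f\ne0}\frac{h(\lambda f)}{h(f)}\le\lambda^p .
\]
Subadditivity of $\sqrt h$ shows that $\bar r$ is finite. The function $\Delta(f):=\bar rh(f)-h(\lambda f)$ is nonnegative and harmonic.

\emph{Step 1: a localized near-maximizer.} Given $\delta>0$, choose $f$ with $\Delta(f)\le\delta h(f)$. Then $\E[\Delta(f_{\tau_t});\tau_t<\infty]\le\delta h(f)$. By Lemma~\ref{l:loc} there is $g\in\F$ with $\omega(g)\ge\eta$ and $\Delta(g)\le C\delta h(g)$. For $a>0$ the function $a^{-p}h(a\,\cdot)$ has all the properties of $h$ listed above, with the same constants and the same $\bar r$. After such a replacement and a translation, we may assume that
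\[
 \|g\|_1=1,\qquad g(0)\ge\eta,\qquad \Delta(g)\le C\delta .
\]

\emph{Step 2: environments that multiply by $\lambda_b$.} Let $J$ be large. A \emph{round} consists of $2J+1$ generations with prescribed weights. Outside the middle generation all weights equal $\mu_+$. In a \emph{plain} round the middle weights equal $\mu_-$. In a \emph{striped} round the middle weight at $y$ is $\mu_+$ if $b$ divides $y_1$, and $\mu_-$ otherwise. With $\Gamma:=\mu_+^{2J}\mu_-$, a plain round acts on $\F$ as $\Gamma P^{2J+1}$. A striped round acts as
\[
 \Gamma\lambda_b\bigl(P^{2J+1}+O(e^{-cJ})\bigr),
\]
with the error measured in the operator norm on $\ell^1$. To see this, expand the stripes in a finite Fourier series. The constant term is $\mu_-\lambda_b$. A term with frequency $\theta e_1\not\equiv0$ contributes a matrix of range $2J+1$ whose entries are at most $C\sup_\xi|\hat P(\xi)\hat P(\xi+\theta e_1)|^J$. This is exponentially small, because $|\hat P|=1$ only at $0$ and at $(\pi,\dots,\pi)$.

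Put $R:=J(2J+1)$. Among the first $K^R$ annuli $\{2iR<|y|_\infty\le2(i+1)R\}$, $i\ge0$, choose one that carries $g$-mass at most $K^{-R}$. It splits the rest of $g$ into an inner part $g^{\rm in}$ and an outer part. For $0\le j\le J$, let $E_j$ be the event that, in the box $\{|y|_\infty\le(2i+1)R\}$, the weights of the first $R$ steps of the chain agree with $j$ striped rounds followed by $J-j$ plain rounds, up to a relative error $e^{-J}/R$ at each site. Then $\P(E_j)\ge c_J>0$, where $c_J$ does not depend on $g$.

During these steps the inner part stays in the box, and the outer part does not meet it. The annulus contributes mass at most $1$ to $g_R$. Given $E_j$, the outer part contributes mass at most $2$ with probability at least $1/2$. Put $g^*:=\Gamma^Jg^{\rm in}P^R$. Since $\Gamma^J\ge e^{cJ^2}$ for large $J$, we conclude that, with probability at least $c_J/2$,
\begin{equation}\label{eq:forced}
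 \|g_R-\lambda_b^jg^*\|_1\le Ce^{-cJ}\lambda_b^j\Gamma^J .
\end{equation}
Note also that $\|g^*\|_1\le\Gamma^J$ and $\|g^*\|_\infty\ge cR^{-d/2}\Gamma^J$.

\emph{Step 3: conclusion.} We have $\E[\Delta(g_R)]=\Delta(g)\le C\delta$. Choose $\delta$ small in terms of $J$. Then for each $j$ some outcome of $g_R$ satisfies both \eqref{eq:forced} and $\Delta(g_R)\le1$. The error in \eqref{eq:forced} is negligible compared with $\|\lambda_b^jg^*\|_\infty$, and this norm tends to infinity. So \eqref{eq:cont} and \eqref{eq:h} give
\[
 h(\lambda\lambda_b^jg^*)=(\bar r+o(1))\,h(\lambda_b^jg^*)
\]
as $J\to\infty$, uniformly in $0\le j\le J$. Multiply $J$ of these relations. With $g'=g^*$ if $\lambda=\lambda_b$, and $g'=\lambda_b^Jg^*$ otherwise, we obtain from \eqref{eq:h} that
\[
 (\bar r+o(1))^J=\frac{h(\lambda^Jg')}{h(g')}\le C\lambda^{pJ}\omega(g^*)^{-p}\le C\lambda^{pJ}R^{dp/2}.
\]
Taking $J$-th roots and letting $J\to\infty$ proves $\bar r\le\lambda^p$.
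\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:rv}]
We first show that $h_{s_k}\to h$ uniformly on $\{\|f\|_1\le K\}$. Otherwise there are $f^k$ in this set for which, along a subsequence, $|h_{s_k}(f^k)-h(f^k)|$ stays bounded away from zero. By \eqref{eq:hup} and \eqref{eq:cont}, deleting all entries smaller than a small constant has a uniformly small effect for large $k$. So we may assume that the supports of the $f^k$ have bounded cardinality. Along a further subsequence, $f^k$ is a sum of finitely many pieces. After translation these converge to functions $g^1,\dots,g^I\in\F$ on fixed finite sets, and their mutual distances tend to infinity. The function $(l,y)\mapsto(g^iP^l)(y)^{p/2}$ is square summable by \eqref{eq:N}. Hence the sum in \eqref{eq:add} vanishes as the pieces move apart. Both $h_{s_k}(f^k)$ and $h(f^k)$ therefore tend to $\sum_ih(g^i)$, a contradiction.

Now fix $f$ and $k$. Let $s$ be so small that $t:=s_k/s\ge\|f\|_1$, and put $\tau=\tau_t$. Then
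\[
 h_s(f)=\E\bigl[h_s(f_\tau);\tau<\infty\bigr]+s^{-p}\,\E\bigl[\phi(s\ip f{w_0});\tau=\infty\bigr].
\]
By \eqref{eq:tail} the second term is at most $C_fs^{2-p}t^{2-p}=C_fs_k^{2-p}$. In the first term, uniform convergence and Lemma~\ref{l:hom} give
\[
 h_s(f_\tau)=t^ph_{s_k}(f_\tau/t)=h(f_\tau)+t^p\,o_k(1),
\]
where $o_k(1)$ is bounded by a deterministic sequence tending to $0$. By \eqref{eq:tau} and \eqref{eq:stop}, $\limsup_{s\to0}|h_s(f)-h(f)|\le C_f\,o_k(1)$. Let $k\to\infty$.
\end{proof}

\section{Local equilibrium}\label{sec:local}

In this section $p>1+2/d$. We write $\eps=\eps_n$ and $\gamma:=\eps/n$, so that $\gamma=\eps^{1+\alpha+o(1)}$. Fix $B<\infty$. We consider solutions of \eqref{eq:rec} that start from zero and receive at most $B$ inputs, each bounded by $B\eps$, the first of them at time $0$.

Such a $u_j(x)$ is at most $B\eps$ times a sum of at most $B$ variables, each distributed like some $W_l$. So \eqref{eq:tail} gives, for $q<p$ and $\zeta>0$,
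\begin{equation}\label{eq:apriori}
 \E[u_j(x)^2]\le C\gamma,\qquad \E[u_j(x)^q]\le C\eps^q,\qquad \P(u_j(x)>\zeta)\le C_\zeta\,\eps^p .
\end{equation}
For $p=2$ we used here that $\ell(t)\asymp\log t$.

\begin{proposition}\label{p:local}
There is $\kappa\in(0,\infty)$, equal to $\sigma^2/2$ if $p\ge2$, with the following property. Suppose that $j_0\ge0$ and that there is no input in $(j_0-\sqrt n,j_0]$. Put $\rho:=\E[u_{j_0}(x_0)]$. Then, uniformly in $u$, $j_0$ and $x_0$ as $n\to\infty$,
\begin{align}
 \E\bigl|u_{j_0}(x_0)-\rho\,w_{j_0}(x_0)\bigr|&=o(\eps),\label{eq:le1}\\
 \E\bigl[\Lambda(u_{j_0}(x_0))\bigr]&=\gamma\bigl(\kappa(\rho/\eps)^{1+\alpha}+o(1)\bigr).\label{eq:le2}
\end{align}
\end{proposition}

\subsection{Comparison with the linear recursion}

We work in the cone of points $(j,y)$ with $j_0-n^{1/8}\le j\le j_0$ and $P^{j_0-j}(x_0,y)>0$. On this cone,
\begin{equation}\label{eq:osc}
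 |\E[u_j(y)]-\rho|\le C\eps n^{-1/8}.
\end{equation}
Indeed, let $j_1=\lceil j_0-\sqrt n\rceil$. By \eqref{eq:mean} and \eqref{eq:apriori}, $\E[u_j]=P^{j-j_1}\E[u_{j_1}]+O(\sqrt n\,\gamma)$. The laws $P^{j-j_1}(y,\cdot)$ and $P^{j_0-j_1}(x_0,\cdot)$ live on the same parity class and have total variation distance at most $Cn^{1/8}/n^{1/4}$. This proves \eqref{eq:osc}.

Fix $q\in(1+2/d,1+\alpha)$ so close to $1+\alpha$ that
\begin{equation}\label{eq:q}
 \eps^q\bigl(n^{-1/8}+n^{(1-a_q)/16}\bigr)=o(\gamma).
\end{equation}
This is possible because $a_{1+\alpha}>1$. Put $D_j:=u_j-\rho w_j$. Let $e(r)$ be the supremum of $\E|D_j(y)|^q$ over the points of the cone with $j\ge j_0-r$. Note that $e(r)\le C\eps^q$. Functions $g\in\F$ that are paired with $D_j$ are always supported in the section of the cone at time $j$.

\begin{lemma}\label{l:key}
Let $r$ be an integer with $n^{1/16}\le r\le\frac12n^{1/8}$, and let $j\ge j_0-r$. Then, uniformly,
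\[
 \E|\ip g{D_j}|^q\le C\|g\|_1^q\Bigl(\omega(g)^c\bigl(\gamma+e(2r)\bigr)+o(\gamma)\Bigr).
\]
\end{lemma}

\begin{proof}
We may assume $\|g\|_1=1$. By \eqref{eq:rec},
\[
 \ip g{D_j}=\ip{gP^r}{D_{j-r}}+\sum_{l=1}^r\ip{gP^l}{(m_{j-l+1}-1)D_{j-l}}-\sum_{l=1}^r\ip{gP^l}{R_{j-l+1}} .
\]
The first term has $q$-th absolute moment at most $C\eps^q(n^{-1/8}+r^{1-a_q})=o(\gamma)$, by \eqref{eq:osc}, Lemma~\ref{l:conc}, \eqref{eq:N} and \eqref{eq:q}. The second has $q$-th absolute moment at most $C\omega(g)^ce(2r)$, by \eqref{eq:mart} and \eqref{eq:N}.

The third term is the nonlinear loss. Its mean is at most $Cr\gamma\le C\eps n^{-1/8}$, which contributes $o(\gamma)$. To bound its fluctuation, split it into dyadic blocks. For $L=1,2,4,\dots$ not exceeding $r$, let $L'=\min(2L-1,r)$ and let $\Sigma_L$ be the sum over $L\le l\le L'$. Then $\Sigma_L\ge0$ and $\E[\Sigma_L]\le CL\gamma$. On the other hand, \eqref{eq:rec} expresses the loss through $u$ itself:
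\[
 \Sigma_L=\ip{gP^{L'}}{u_{j-L'}}-\ip{gP^{L-1}}{u_{j-L+1}}+\sum_{l=L}^{L'}\ip{gP^l}{(m_{j-l+1}-1)u_{j-l}} .
\]
We apply Lemma~\ref{l:conc} and \eqref{eq:mart} with exponent $2$, and then \eqref{eq:apriori} and \eqref{eq:N}. This gives
\[
 \Var(\Sigma_L)\le C\gamma N_2(gP^{L-1})\le C\gamma\min\bigl(L^{1-d/2},\omega(g)^c\bigr).
\]
H\"older's inequality, in the form
\begin{equation}\label{eq:holder}
 \E|Y|^q\le(\E|Y|)^{2-q}\,(\E[Y^2])^{q-1},
\end{equation}
now yields
\[
 \E|\Sigma_L-\E[\Sigma_L]|^q\le C\gamma\min\bigl(L^{1-a_q},\,L^{2-q}\omega(g)^c\bigr).
\]
Since $a_q>1$, the $L^q$-norms sum over dyadic $L$ to at most $C\gamma^{1/q}\omega(g)^c$.
\end{proof}

\begin{lemma}\label{l:D}
For $j\ge j_0-n^{1/16}$ and $(j,y)$ in the cone,
\begin{equation}\label{eq:D}
 \E|D_j(y)|^q\le C\gamma,\qquad \E|\ip g{D_j}|^q\le C\|g\|_1^q\,\gamma\bigl(\omega(g)^c+o(1)\bigr).
\end{equation}
\end{lemma}

\begin{proof}
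Let $g_k^{j,y}:=\delta_yA_j\cdots A_{j-k+1}$. This is a translate of a copy of $W_k(\cdot)$, and it is independent of $D_{j-k}$. Iterating $D_j=A_jD_{j-1}-PR_j$ and using $A_t\le KP$, we get
\begin{equation}\label{eq:kstep}
 |D_j(y)|\le|\ip{g_k^{j,y}}{D_{j-k}}|+C_k\sum_{i=1}^k(P^iu_{j-i}^2)(y).
\end{equation}
The last sum has $q$-th moment at most $C_k\gamma$, since $u^{2q}\le u^2$. We apply Lemma~\ref{l:key} conditionally on $g_k^{j,y}$. For fixed $k$, large $n$ and $r$ as in that lemma, this gives
\[
 e(r/2)\le C_k\gamma+C\theta_k\,e(2r).
\]
By Lemma~\ref{l:deloc} we can fix $k$ with $C\theta_k\le4^{-16}$. Starting from $r=4\lceil n^{1/16}\rceil$, we can iterate at least $\frac1{16}\log_4n-C$ times. Hence $e(2\lceil n^{1/16}\rceil)\le C\gamma+Cn^{-1}\eps^q\le C\gamma$. One more application of Lemma~\ref{l:key} gives the second claim.
\end{proof}

Since $q<1+\alpha$, we have $\gamma^{1/q}=o(\eps)$. So \eqref{eq:D} proves \eqref{eq:le1}. It remains to prove \eqref{eq:le2}. We abbreviate $u=u_{j_0}(x_0)$, $w=w_{j_0}(x_0)$ and $D=u-\rho w$.

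\subsection{The regime $p\ge2$}

Here $\gamma=\eps^2\ell(n)$ and $\eps^p=o(\gamma)$. For $\zeta\in(0,1)$, the bounds \eqref{eq:tail}, \eqref{eq:apriori} and \eqref{eq:D} give
\[
 \E\bigl[(u-\min(\rho w,1))^2\bigr]\le\E[\min(|D|,1)^2]\le C\zeta^{2-q}\gamma+C_\zeta\eps^p,
 \qquad
 \E[u^3]\le C\zeta\gamma+C_\zeta\eps^p .
\]
As $\zeta$ is arbitrary, both quantities are $o(\gamma)$. Thus \eqref{eq:Lambda} yields $\E[\Lambda(u)]=\frac12\sigma^2\rho^2\ell(1/\rho)+o(\gamma)$.

For $\zeta\eps\le\rho\le C\eps$ we have $\ell(1/\rho)/\ell(n)\to1$ uniformly. This is clear if $p>2$. If $p=2$, it follows from $|\ell(t)-\ell(t')|\le C|\log(t/t')|$ and $\ell(n)\asymp\log n$. Smaller $\rho$ are covered by the monotonicity of $\rho\mapsto\rho^2\ell(1/\rho)$. This proves \eqref{eq:le2}.

\subsection{The regime $1+2/d<p<2$}

Here $\gamma=\eps^p$ and $\eps^2=o(\gamma)$. Now the main contribution to $\E[\Lambda(u)]$ comes from values of $u$ of order one, where the linear approximation fails. We therefore keep the last $k$ generations nonlinear and put
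\[
 \tilde u:=\Psi_{j_0}\cdots\Psi_{j_0-k+1}\bigl(1-e^{-\rho w_{j_0-k}}\bigr)(x_0).
\]
We claim that
\begin{equation}\label{eq:tilde}
 \lim_{k\to\infty}\limsup_{n\to\infty}\gamma^{-1}\E\bigl[(u-\tilde u)^2\bigr]=0 .
\end{equation}

Since $\phi$ is $1$-Lipschitz, $|u_j-(1-e^{-\rho w_j})|\le|D_j|+\phi(\rho w_j)\le2|D_j|+u_j^2$. Consequently
\begin{equation}\label{eq:tilde2}
 (u-\tilde u)^2\le|u-\tilde u|^q\le\ip{g_k^{j_0,x_0}}{2|D_{j_0-k}|+u_{j_0-k}^2}^q .
\end{equation}
Let $g$ be deterministic with $\|g\|_1=1$. The variable $\ip g{u_j^2}$ has mean at most $C\gamma$. It is bounded by $\ip g{u_j}$, whose second moment is at most $C\gamma\,\omega(g)^c+C\eps^2$ by Lemma~\ref{l:conc}. So \eqref{eq:holder} gives
\begin{equation}\label{eq:usq}
 \E\bigl[\ip g{u_j^2}^q\bigr]\le C\gamma\bigl(\omega(g)^c+o(1)\bigr).
\end{equation}
Next we use \eqref{eq:kstep} at time $j=j_0-k$, with a second fixed length $l$ in place of $k$. By \eqref{eq:D}, its first term has $q$-th moment at most $\gamma(C\theta_l+o(1))$ for every $y$. Its other terms are covered by \eqref{eq:usq}, because $\omega(gP^i)\le\omega(g)$. Minkowski's inequality yields
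\[
 \E\bigl[\ip g{|D_{j_0-k}|}^q\bigr]\le\gamma\bigl(C\theta_l+C_l\,\omega(g)^c+o(1)\bigr).
\]
We insert the last two bounds into \eqref{eq:tilde2}, conditionally on $g_k^{j_0,x_0}$. The upper limit in \eqref{eq:tilde} is then at most $C\theta_l+C_l\theta_k$. Letting $k\to\infty$ and then $l\to\infty$ proves \eqref{eq:tilde}.

The offspring numbers are bounded. So the conditional expectation of $\Lambda(\tilde u)$ given $w_{j_0-k}$ is a polynomial in finitely many of the variables $e^{-\rho w_{j_0-k}(y)}$. After a translation it has the form $\sum_fb_f\exp(-\rho\ip f{w_{j_0-k}})$. The sum runs over finitely many $f\in\F$, and the coefficients depend only on $k$. This expression vanishes to second order at $\rho w_{j_0-k}=0$. Hence $\sum_fb_f=0$ and $\sum_fb_ff=0$, and we may replace each exponential by $\phi$. Proposition~\ref{p:rv} gives
\[
 \E[\Lambda(\tilde u)]=\rho^p\sum_fb_f\,h_\rho(f)=\kappa_k\rho^p+o(\gamma),\qquad \kappa_k:=\sum_fb_f\,h(f).
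\]
We have $|\Lambda(u)-\Lambda(\tilde u)|\le C|u-\tilde u|(u+|u-\tilde u|)$. So \eqref{eq:apriori}, \eqref{eq:tilde} and the Cauchy--Schwarz inequality imply
\begin{equation}\label{eq:kappak}
 \lim_{k\to\infty}\limsup_{n\to\infty}\gamma^{-1}\bigl|\E[\Lambda(u)]-\kappa_k\rho^p\bigr|=0 .
\end{equation}

Finally consider the particular solution with the single input $\chi\equiv\eps$, and take $j_0=\lceil\sqrt n\rceil$. Then $\rho\sim\eps$, so \eqref{eq:kappak} shows that $(\kappa_k)$ is a Cauchy sequence. Call its limit $\kappa$. Now \eqref{eq:kappak} is \eqref{eq:le2}. For the same solution, \eqref{eq:tail} and \eqref{eq:D} give, for fixed $t>0$ and large $n$,
\[
 \P(u>t)\ge\P(\rho w>2t)-\P(|D|>t)\ge(ct^{-p}-Ct^{-q})\gamma .
\]
Since $q<p$, the bracket is positive for small $t$. By \eqref{eq:Lambda} we obtain $\kappa>0$. This completes the proof of Proposition~\ref{p:local}. \qed

\section{Superprocess approximation}\label{sec:super}

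\begin{proof}[Proof of Theorem~\ref{t:super}]
Put $N:=\lfloor nt_k\rfloor$ and $j_i:=N-\lfloor nt_i\rfloor$. Let $u$ receive the input $\eps\varphi_i(\cdot/\sqrt n)$ at time $j_i$, for $i=1,\dots,k$. For one ancestor at the origin, the conditional expectation of $\exp(-\sum_i\ip{X^n_{t_i}}{\varphi_i})$ given $\Pi$ has the same law as $1-u_N(0)$.

Each input increases $\E[u_j]$ by $\eps\varphi_i(\cdot/\sqrt n)+O(\eps^2)$. We sum \eqref{eq:mean}, using \eqref{eq:le2} for all but $O(\sqrt n)$ generations and \eqref{eq:apriori} for the rest. The bounded functions $V^n_j:=\E[u_j]/\eps$ then satisfy
\[
 V^n_j=\sum_{i\colon j_i\le j}P^{j-j_i}\varphi_i(\cdot/\sqrt n)-\frac\kappa n\sum_{l<j}P^{j-l}\bigl((V^n_l)^{1+\alpha}\bigr)+o(1),
\]
uniformly in space and in $j\le N$. The solution of \eqref{eq:V} is uniformly continuous between the times $t_i$. By the central limit theorem, $V_{(N-j)/n}(\cdot/\sqrt n)$ satisfies the same relation, except for boundedly many $j$ next to the input times. Gronwall's lemma yields $V^n_N(0)\to V_0(0)$, which is \eqref{eq:canonical}.

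By \eqref{eq:le1}, $u_N(0)/\eps-V_0(0)w_N(0)\to0$ in $L^1$. Different ancestors are independent given $\Pi$. So for $\lfloor z/\eps\rfloor$ ancestors the Laplace functional equals
\[
 \E\bigl[(1-u_N(0))^{\lfloor z/\eps\rfloor}\bigr]\longrightarrow\E\bigl[\exp(-zW_\infty V_0(0))\bigr].
\]
The limit is the Laplace functional of $X$ started from $zW_\infty\delta_0$.
\end{proof}

\section{Asymptotic behavior of the survival probability}\label{sec:survival}

We prove Theorem~\ref{t:survival} one regime at a time. Note that $\pi_n\to0$, because $\pi_{n+1}\le G_1(\pi_n)\le\pi_n-c\pi_n^2$.

\subsection{The regimes with $p>1+2/d$}

Take $k=1$ and a constant test function in \eqref{eq:canonical}. By monotonicity we get, for all $t,\lambda>0$ and every sequence $v_n\sim\lambda\eps_n$,
\begin{equation}\label{eq:ode}
 \lim_{n\to\infty}\eps_n^{-1}G_{\lfloor tn\rfloor}(v_n)=(\lambda^{-\alpha}+\kappa\alpha t)^{-1/\alpha}.
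\end{equation}
Since $\pi_n\ge G_n(\lambda\eps_n)$, letting $\lambda\to\infty$ gives $\liminf\pi_n/\eps_n\ge(\kappa\alpha)^{-1/\alpha}$.

For the upper bound, \eqref{eq:ode} and regular variation provide an integer $t$ with $G_{tn}(\eps_n)\le\eps_{2n}$ for all $n\ge n_0$. Choose $N_0$ with $\pi_{N_0}\le\eps_{n_0}$. By \eqref{eq:jensen}, $\pi_N\le\eps_{2^in_0}$ whenever $N\ge N_0+t2^in_0$. Hence $\pi_n=O(\eps_n)$. Given $\delta\in(0,1)$, there is thus $\lambda<\infty$ with $\pi_{\lfloor\delta n\rfloor}\le\lambda\eps_n$ for large $n$. Then $\pi_n\le G_{\lfloor(1-\delta)n\rfloor}(\lambda\eps_n)$, and \eqref{eq:ode} gives $\limsup\pi_n/\eps_n\le(\kappa\alpha(1-\delta))^{-1/\alpha}$. Therefore
\begin{equation}\label{eq:kolm}
 \pi_n\sim(\kappa\alpha)^{-1/\alpha}\eps_n ,
\end{equation}
which is \eqref{eq:s1}, \eqref{eq:s2} and \eqref{eq:s3}.

\subsection{The regime $p=1+2/d$}

If $u_0\equiv v$, then $u_j(0)$ is stochastically dominated by $\min(1,vW_j)$. So \eqref{eq:mean} and \eqref{eq:tail} give $G_n(v)\ge v-Cnv^p$. The choice $v=(2Cn)^{-1/(p-1)}$ yields $\pi_n\ge cn^{-d/2}$.

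For the upper bound let $s>p$. By \eqref{eq:tail} there are $t>1$ and $N$ with $\P(\max_{n\le N,\,x}W_n(x)>t)\ge t^{-s}$. Restarting from the first point at which the level $t$ is exceeded, we get $\P(\max_{n\le iN}W_n>t^i)\ge t^{-is}$ for all $i\ge1$. For small $v$ let $i$ be minimal with $t^i\ge2/v$, and put $T=iN$. Then $T\le C\log(1/v)$, and Doob's inequality gives
\[
 v-G_T(v)\ge\E\bigl[(vW_T-1)^+\bigr]\ge\P\Bigl(\max_{n\le T}vW_n>2\Bigr)\ge cv^s .
\]
By \eqref{eq:jensen}, the survival probability falls from $v$ to $v/2$ within $Cv^{1-s}\log(1/v)$ generations. Hence $\pi_n\le n^{-1/(s-1)+o(1)}$. Letting $s\downarrow p$ proves \eqref{eq:s4}.

\subsection{The regime $p=1$}

Resampling one generation of the environment changes $\log W_n$ by at most $2\log K$. By Proposition~\ref{p:input} and Azuma's inequality, $\P(W_n>e^{-cn})\le Ce^{-cn}$. As $\pi_n\le\E[\min(1,W_n)]$, this gives \eqref{eq:s5} and completes the proof of Theorem~\ref{t:survival}. \qed

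\section{The process conditioned on survival}\label{sec:cond}

\begin{proof}[Proof of Corollary~\ref{c:cond}]
The conditional expectation in \eqref{eq:yaglom} equals $1-G_n(1-e^{-\lambda\pi_n})/\pi_n$. Its limit follows from \eqref{eq:ode} and \eqref{eq:kolm}.

Now let $u_0\equiv1$. By \eqref{eq:Lambda}, \eqref{eq:mean} and \eqref{eq:kolm},
\[
 \E[u_n(0)^2]\le C(\pi_n-\pi_{n+1})=o(\pi_n).
\]
Start the process from $z$ individuals at arbitrary sites. By the Bonferroni and Cauchy--Schwarz inequalities, it survives for $n$ generations with a probability between $z\pi_n-z^2\E[u_n(0)^2]$ and $z\pi_n$. This probability is therefore asymptotic to $z\pi_n$. Under $\P$ the process $(Z_t)$ is a Markov chain, because the generations of $\Pi$ are independent. Moreover, $\pi_{n-t}/\pi_n\to1$ and $|Z_t|\le K^t$. Conditioning on $Z_0,\dots,Z_t$ and using bounded convergence gives \eqref{eq:Q}.
\end{proof}

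\end{document}
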